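\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\A}{{\cal A}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\T}{{\cal T}}
\newcommand{\dist}{{\rm dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}
\begin{center}
{\Large Stationary random measures on flats are invariant\\[1mm]
along the subspaces they span}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a stationary random measure on the $k$-flats of $\RR^d$, with
locally finite intensity, is a countable sum of measures, each of which is
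invariant along the subspace spanned by the directions of its flats. In
particular, if it has no outer degeneracies, then it is a.s.\ translation
invariant. This settles the invariance problem of Davidson, Krickeberg,
Papangelou and Kallenberg for all $k$ and $d$, under first moments. We also
describe the conditional law of a stationary $k$-flat process given its tail
$\sigma$-algebra.
\end{abstract}

Keywords: Stochastic geometry; Flat process; Random measure; Ergodic theory;
Tail $\sigma$-algebra

AMS subject classification: 60D05, 60G57, 60G55, 37A25

\section{Introduction}

Mart\'{\i}nez and Nagel \cite{mn} proved tail triviality for STIT
tessellations. They also observed that it fails for Poisson hyperplane
tessellations, because hyperplanes are unbounded. The present paper deals with
the second side of this comparison. Which dependencies can a stationary system
of unbounded flats have at all?

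\medskip

This is one of the oldest questions of stochastic geometry. Davidson \cite{dav}
conjectured that stationary line processes in the plane without parallel lines
are Cox processes, and Kallenberg \cite{k77} found a counterexample built from a
random lattice. The positive results of Papangelou \cite{p74,p76} and Kallenberg
\cite{k1,k2,k3} rest on the following \emph{invariance problem}. Let $\eta$ be a
random measure on the $k$-flats of $\RR^d$ whose law is translation invariant.
When is almost every realization of $\eta$ translation invariant?

\medskip

There is an evident obstruction: the flats may lie in the hyperplanes of a
stationary hyperplane process. One says that $\eta$ has an \emph{outer
degeneracy} if it charges the flats parallel to some, possibly random,
hyperplane. The second moment method of Davidson and Krickeberg \cite{dav,kri},
developed in \cite{p76,k1}, gives invariance when the directions of almost every
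pair of flats span $\RR^d$. This requires $2k\ge d$. Kallenberg \cite{k2} proved
that the absence of outer degeneracies suffices in two cases:
\begin{itemize}
\item $\eta$ is absolutely continuous with respect to a fixed measure;
\item $k=d-2\ge2$, first moments exist, and $\eta$ has no inner degeneracies
either (it does not charge the flats parallel to a line).
\end{itemize}
Further sufficient conditions on the second moment measure are given in
\cite{k3}, and the theory is presented in \cite[Chapter 11]{kbook}. As far as we
know, the general case has remained open, already for lines in $\RR^3$.

\medskip

Our main result is Theorem \ref{main} in Section \ref{results}. It describes all
stationary random measures with locally finite intensity, degenerate or not, for
all $k$ and $d$. It implies that outer degeneracies are the only obstruction to
invariance. The proof, in Section \ref{proof1}, uses no second moments. Two flats
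with very close directions drift apart very slowly, and comparing ergodic
averages along them produces a new direction of invariance. This idea is borrowed
from Ratner's work on horocycle flows \cite{rat}.

\medskip

Theorems \ref{indep} and \ref{structure}, proved in Section \ref{proof2}, treat
point processes of flats in every codimension. Given the tail $\sigma$-algebra,
flats of different directions are independent. Together with Theorem \ref{main},
this splits a process without parallel flats into Poisson processes which are
homogeneous along subspaces, and single flats whose possible directions are
determined by the tail. We do not classify the latter part.

\medskip

In Section \ref{comp} we compare the results with the known examples, and we
apply them to the ideal gas and to deterministic systems of flats.

\section{Random measures on the space of flats}

\subsection{Notation}

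Fix $1\le k<d$. Let $\G$ be the set of all linear subspaces of $\RR^d$, and let
$P_V$ be the orthogonal projection onto $V\in\G$. The metric $\|P_V-P_W\|$ makes
$\G$ compact. Let $\A$ be the locally compact space of $k$-flats in $\RR^d$ (see
\cite{sw}). The \emph{direction} $U(F)\in\G$ of a flat $F$ is its translate
through the origin. Two flats of $\A$ are \emph{parallel} if their directions are
equal. We write $B_r$ for the closed ball of radius $r$ about the origin and
$[B_r]=\{F\in\A:F\cap B_r\ne\emptyset\}$.

\medskip

Let $\MM$ be the Polish space of measures on $\A$ which are finite on all
$[B_r]$, with the vague topology. We put $m(f)=\int f\,dm$. The image of $m$
under $F\mapsto F-z$ is denoted by $\theta_zm$. This defines a continuous action
of $\RR^d$ on $\MM$. We call $m$ \emph{$V$-invariant} if $\theta_zm=m$ for all
$z\in V$, and \emph{invariant} if this holds for $V=\RR^d$.

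A random element $\eta$ of $\MM$ is \emph{stationary} if every $\theta_z\eta$ has
the law of $\eta$. Throughout the paper, stationary random measures and flat
processes are assumed to have locally finite intensity:
\begin{equation}\label{intensity}
\EE\,\eta([B_r])<\infty\quad\hbox{for all } r>0 .
\end{equation}

\subsection{Essential subspaces}

A measure $m\in\MM$ has an \emph{outer degeneracy} if
$m\{F:U(F)\subseteq V\}>0$ for some $V\in\G$ with $V\neq\RR^d$. We sort the
degeneracies by induction on $\dim V$.

\begin{definition}
For $m\in\MM$ and $V\in\G$, let $D_V$ be the set of flats whose direction is
contained in $V$, but in no essential subspace of dimension less than $\dim V$.
The subspace $V$ is \emph{essential} if $m(D_V)>0$. The restriction of $m$ to
$D_V$ is denoted by $m_V$.
\end{definition}

\begin{lemma}\label{essential}
There are at most countably many essential subspaces, and $m=\sum_Vm_V$.
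Moreover,
\begin{equation}\label{span}
m_V\{F:U(F)\subseteq V'\}=0\quad\hbox{whenever } V\not\subseteq V' .
\end{equation}
\end{lemma}

\begin{proof}
If $V\not\subseteq V'$, then $V''=V\cap V'$ has smaller dimension than $V$.
Consider the flats of $D_V$ with direction in $V'$. If $V''$ is essential, there
are none. Otherwise they belong to the null set $D_{V''}$. This proves
(\ref{span}).

Hence $m(D_V\cap D_{V'})=0$ for $V\ne V'$. As $m$ is $\sigma$-finite, only
countably many subspaces of each dimension are essential, which also shows
inductively that the sets $D_V$ are Borel. Finally, a flat lies in $D_V$ if $V$
is an essential subspace of least dimension containing its direction, and it lies
in $D_{\RR^d}$ if there is no such subspace.
\end{proof}

\subsection{Shifts which depend on the direction}

Let $\Omega$ be a Polish space with a continuous action $(\theta_z)$ of $\RR^d$
and an invariant probability measure $\PP$. By a \emph{stationary random measure
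on $\Omega$} we mean a Borel map $\eta:\Omega\to\MM$ which satisfies
(\ref{intensity}) and, for each $z$, $\eta\circ\theta_z=\theta_z\eta$ a.s. Every
stationary random measure can be realized in this way with $\Omega=\MM$. The
Campbell measure of $\eta$ is
$$
C(d\omega,dF)=\PP(d\omega)\,\eta(\omega)(dF).
$$
It is finite on the sets $\Omega\times[B_r]$, and it is preserved by the maps
$T_z(\omega,F)=(\theta_z\omega,F-z)$.

\begin{lemma}\label{shift}
Let $w:\Omega\times\G\to\RR^d$ be Borel, with $w(\theta_z\omega,U)=w(\omega,U)$
for all $z,\omega,U$. Write $w$ for $w(\omega,U(F))$. Then the map
$(\omega,F)\mapsto(\theta_w\omega,F)$ preserves $C$ if and only if the map
$F\mapsto F+w$ preserves $\eta(\omega)$ for almost all $\omega$.
\end{lemma}

\begin{proof}
We first show that $T_w$ preserves $C$. The sets $\{|w|\le n\}$ are invariant
under all $T_z$, so we may assume that $w$ is bounded. Let $w_n$ be obtained by
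rounding $w$ to $n^{-1}\mathbb{Z}^d$. The level sets of $w_n$ are invariant under
all $T_z$, and so $T_{w_n}$ preserves $C$. If $\Phi$ is bounded, continuous and
zero outside some $\Omega\times[B_r]$, dominated convergence gives
$$
\int\Phi\circ T_w\,dC=\lim_n\int\Phi\circ T_{w_n}\,dC=\int\Phi\,dC .
$$
Thus $T_w$ preserves $C$, and so does its inverse $T_{-w}$.

Since $(\theta_w\omega,F)=T_w(\omega,F+w)$, the first map in the statement
preserves $C$ exactly when $(\omega,F)\mapsto(\omega,F+w)$ does. The claim
follows by uniqueness of the disintegration of $C$ over $\omega$.
\end{proof}

A flat is not moved by a vector of its own direction. Therefore
\begin{equation}\label{along}
(\omega,F)\mapsto(\theta_{P_{U(F)}a}\,\omega,F)\ \hbox{ preserves } C
\hbox{ for every } a\in\RR^d .
\end{equation}

We call a function $Z$ on $\Omega$ \emph{shift-Lipschitz} if it is bounded and
Borel, and $|Z(\theta_z\omega)-Z(\omega)|\le c|z|$ for a constant $c$ and all
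$z,\omega$. If $Z$ is bounded and Borel and $\psi$ is a smooth probability
density with compact support, then
\begin{equation}\label{smooth}
Z_\psi=\int\psi(z)\,Z\circ\theta_z\,dz
\end{equation}
is shift-Lipschitz. As the support of $\psi$ shrinks to $0$, we have
$Z_\psi\to Z$ pointwise if $Z$ is continuous, and hence in $L^1(\PP)$ in general.

\section{Flat processes and the tail $\sigma$-algebra}\label{tail}

A \emph{flat process} $\xi$ is a simple point process on $\A$. We identify it
with its set of flats. For a Borel set $I\subseteq\G$, let $\xi^I$ consist of the
flats of $\xi$ with direction in $I$.

\medskip

The tail $\sigma$-algebra of \cite{mn} is defined by what is seen outside large
windows in $\RR^d$. A flat is determined by its part outside any window, so for
flats nothing is lost in that tail. We use instead the tail $\sigma$-algebra of
$\xi$ as a point process on $\A$ (cf.\ \cite[Section 12.3]{dvj}). Let $\pi_rm$ be
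the restriction of $m\in\MM$ to the flats which miss $B_r$.

\begin{definition}
The \emph{tail $\sigma$-algebra} of $\xi$ is
$\T=\bigcap_{r\in\NN}\sigma(\pi_r\xi)$.
\end{definition}

We realize $\xi$ as the identity on $\Omega=\MM$. A Borel function $Z$ is then
$\T$-measurable if and only if $Z=Z\circ\pi_r$ for all $r$. This property passes
to $Z\circ\theta_z$ and to $Z_\psi$. So $\T$ is translation invariant, and every
bounded $\T$-measurable function is an $L^1$-limit of uniformly bounded,
shift-Lipschitz, $\T$-measurable functions.

Conditional expectations of random measures are defined through regular
conditional distributions. Conditioning a stationary random measure on a
translation invariant $\sigma$-algebra gives a stationary random measure with the
same intensity. In particular this applies to
\begin{equation}\label{mu}
\mu=\EE(\xi\,|\,\T).
\end{equation}

\section{Main results}\label{results}

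\begin{theorem}\label{main}
Let $\eta$ be a stationary random measure on the $k$-flats of $\RR^d$ with
locally finite intensity. Then almost surely, for every essential subspace $V$ of
$\eta$, the component $\eta_V$ is $V$-invariant.
\end{theorem}

Without outer degeneracies, only $\RR^d$ can be essential. So we obtain the
answer to the invariance problem.

\begin{corollary}\label{invariance}
If, in addition, $\eta$ has a.s.\ no outer degeneracy, then it is a.s.\
invariant.
\end{corollary}

The next theorem allows parallel flats.

\begin{theorem}\label{indep}
Let $\xi$ be a stationary flat process. Almost surely, the conditional law of
$\xi$ given $\T$ makes $\xi^{I_1},\ldots,\xi^{I_n}$ independent for all pairwise
disjoint Borel sets $I_1,\ldots,I_n\subseteq\G$.
\end{theorem}

\begin{theorem}\label{structure}
Let $\xi$ be a stationary flat process which has a.s.\ no two parallel flats, and
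let $\mu$ be given by (\ref{mu}). Conditionally on $\T$, the process $\xi$ is
distributed as a union of independent processes, one for each essential subspace
$V$ of $\mu$.
\begin{itemize}
\item[(i)] If $\dim V=k$, the process has at most one flat, and its intensity
measure is $\mu_V$.
\item[(ii)] If $\dim V>k$, it is a Poisson process with the $V$-invariant
intensity measure $\mu_V$.
\end{itemize}
\end{theorem}

A \emph{mixed Poisson process} is a Cox process whose directing measure is a.s.\
invariant.

\begin{corollary}\label{poisson}
Let $\xi$ be as in Theorem \ref{structure}.
\begin{itemize}
\item[(a)] $\xi$ is a Poisson process if and only if $\T$ is trivial.
\item[(b)] Assume that a.s.\ each hyperplane is parallel to only finitely many
flats of $\xi$, and that a.s.\ $\mu$ charges no single direction. Then $\xi$ is a
mixed Poisson process.
\end{itemize}
\end{corollary}

\section{Proof of Theorem \ref{main}}\label{proof1}

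We enlarge the direction of each flat, step by step, to a subspace along which
$\eta$ is invariant. A deterministic lemma shows that this procedure can stop at
only countably many subspaces. The lemma is a pathwise relative of the theorem of
Pugh and Shub \cite{ps} on the ergodic elements of an $\RR^d$-action.

\medskip

Let $(f_j:j\in\NN)$ be $1$-Lipschitz functions from $\RR^d$ to $[-1,1]$. By a
\emph{cube} we mean an axis-parallel cube $Q\subset\RR^d$ with rational vertices
and volume $|Q|>0$. For $W\in\G$, $y\in\RR^d$ and $N\in\NN$ put
\begin{align*}
A_N(j,y,Q,W)&=\frac1{|Q|}\int_Qf_j(y+NP_Wa)\,da,\\
f_j^W(y)&=\limsup_{N\to\infty}A_N(j,y,[0,1]^d,W).
\end{align*}
Both are $1$-Lipschitz in $y$. Adding $e\in W$ to $y$ amounts to shifting the
cube by $e/N$, so $f_j^W$ is invariant under translations in $W$. Hence
$$
W^+=\{e\in\RR^d:\ f_j^W(y+te)=f_j^W(y)\ \hbox{ for all } j\in\NN,\
y\in\RR^d,\ t\in\RR\}
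$$
is a linear subspace which contains $W$.

\begin{definition}
The subspace $W$ is \emph{regular} if $A_N(j,y,Q,W)\to f_j^W(y)$ as
$N\to\infty$, for all $j$, all $y\in\RR^d$ and all cubes $Q$.
\end{definition}

It suffices to check regularity for $y\in\QQ^d$, so this is a Borel condition.
The subspace $W^+$ is the zero set of
$$
e\mapsto\sum_j2^{-j}\sup_{y\in\QQ^d,\ t\in\QQ\cap[0,1]}
|f_j^W(y+te)-f_j^W(y)| ,
$$
which is continuous in $e$ and Borel in $W$. So $W\mapsto W^+$ is Borel. Both
statements hold jointly in any parameter on which the $f_j$ depend measurably.
Note also that $W^+$ does not change when all $f_j$ are translated by the same
vector.

\begin{lemma}\label{countable}
There are at most countably many regular subspaces $W$ with $W^+=W$.
\end{lemma}

\begin{proof}
Otherwise these subspaces form an uncountable Borel set, which carries a
non-atomic probability measure. By Egorov's theorem it has a subset $K$ of
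positive measure such that, for each of the countably many triples $(j,y,Q)$ with
$y\in\QQ^d$, the convergence $A_N(j,y,Q,W)\to f_j^W(y)$ is uniform in $W\in K$.
The averages are continuous in $W$. Hence $W\mapsto f_j^W(y)$ is continuous on
$K$ for $y\in\QQ^d$.

As $K$ is uncountable, there are $W,W_n\in K$ with $W_n\ne W$ and $W_n\to W$. Put
$$
N_n=\big\lfloor\|P_{W_n}-P_W\|^{-1}\big\rfloor,\qquad
L_n=N_n(P_{W_n}-P_W).
$$
Then $N_n\to\infty$. After passing to a subsequence, $L_n$ converges to a
symmetric matrix $L$ with $\|L\|=1$.

Fix $j$, points $y,a_0\in\QQ^d$, and a cube $Q$ with centre $a_0$ and diameter
$\delta$. Uniform convergence and continuity on $K$ give
\begin{equation}\label{first}
A_{N_n}(j,y,Q,W_n)\to f_j^W(y).
\end{equation}
On the other hand,
$$
y+N_nP_{W_n}a=y+L_na+N_nP_Wa,
$$
and $|L_na-La_0|\le\delta+o(1)$ uniformly in $a\in Q$. Therefore
\begin{equation}\label{second}
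\big|A_{N_n}(j,y,Q,W_n)-A_{N_n}(j,y+La_0,Q,W)\big|\le\delta+o(1).
\end{equation}
Since $W$ is regular, the second average in (\ref{second}) tends to
$f_j^W(y+La_0)$. We combine this with (\ref{first}) and let $\delta\to0$, to get
$$
f_j^W(y+La_0)=f_j^W(y).
$$
By continuity this holds for all $y,a_0\in\RR^d$. So the range of $L$ is
contained in $W^+=W$. This means $P_WL=L$, and by symmetry $LP_W=L$.

Now insert $P_{W_n}=P_W+L_n/N_n$ into $P_{W_n}^2=P_{W_n}$. This gives
$L_n=P_WL_n+L_nP_W+L_n^2/N_n$, and in the limit
$$
L=P_WL+LP_W=2L .
$$
This contradicts $\|L\|=1$.
\end{proof}

We return to $\eta$, realized on $\Omega=\MM$, and to its Campbell measure $C$.
Take a countable family of bounded continuous functions which determines finite
measures on $\Omega$. Smooth them as in (\ref{smooth}) along a sequence of
densities with shrinking supports, and multiply the results by suitable positive
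constants. We obtain a family $(\varphi_j:j\in\NN)$ which still determines finite
measures, and such that for each $\omega$ the functions
$$
f_j(y)=\varphi_j(\theta_y\omega)
$$
are $1$-Lipschitz with values in $[-1,1]$. From now on regularity, $f_j^W$ and
$W^+$ refer to these functions, and so they depend on $\omega$.

\begin{definition}
A Borel map $W:\Omega\times\G\to\G$ is \emph{admissible} if
$W(\theta_z\omega,U)=W(\omega,U)\supseteq U$ for all $z,\omega,U$, and if for
every $a\in\RR^d$ the map
$$
S_a(\omega,F)=(\theta_{P_Wa}\,\omega,F),\qquad W=W(\omega,U(F)),
$$
preserves $C$.
\end{definition}

\begin{lemma}\label{enlarge}
Let $W$ be admissible. Then $W(\omega,U(F))$ is regular for $C$-almost all
$(\omega,F)$, and the map $(\omega,U)\mapsto W(\omega,U)^+$ is admissible.
\end{lemma}

\begin{proof}
Since $W$ is unchanged by translations of $\omega$, the maps $S_a$ form a
measurable action of $\RR^d$. It preserves the finite restriction of $C$ to
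$\Omega\times[B_r]$, for every $r$.

We apply the pointwise ergodic theorem for increasing convex sets
\cite[Section 12.2]{dvj} to the function
$(\omega,F)\mapsto\varphi_j(\theta_y\omega)$, where $y\in\QQ^d$. If $Q_0$ is a
box with one vertex at the origin, the averages over $a\in NQ_0$ converge
$C$-a.e., and the limit does not depend on $Q_0$. Up to a null set, the indicator
of a cube is a finite signed sum of indicators of such boxes. Thus the averages
over $NQ$ have the same limit for every cube $Q$. This proves regularity.

The map $W^+$ is Borel, contains $U$, and is unchanged by translations of
$\omega$. Fix $a\in\RR^d$ and a bounded Borel function $g\ge0$ on $\A$ with
compact support. As $S_{Nb}$ preserves $C$ and does not change $W^+$ or $F$,
$$
\int\varphi_j(\theta_{P_{W^+}a}\,\omega)\,g(F)\,dC
=\int\varphi_j(\theta_{P_{W^+}a+NP_Wb}\,\omega)\,g(F)\,dC .
$$
We integrate over $b\in[0,1]^d$ and let $N\to\infty$. Regularity and the
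definition of $W^+$ yield
$$
\int\varphi_j(\theta_{P_{W^+}a}\,\omega)\,g(F)\,dC
=\int f_j^W(P_{W^+}a)\,g(F)\,dC=\int f_j^W(0)\,g(F)\,dC .
$$
So the left side does not depend on $a$. Since the $\varphi_j$ determine finite
measures, $(\omega,F)\mapsto(\theta_{P_{W^+}a}\,\omega,F)$ preserves $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{along}), $W_0(\omega,U)=U$ is admissible. By Lemma \ref{enlarge}, so are
the maps $W_{i+1}=W_i^+$. For fixed $(\omega,U)$ these subspaces increase, and
they stay constant once two consecutive ones agree. Hence $W=W_d$ satisfies
$W^+=W$. By Lemmas \ref{enlarge}, \ref{countable} and \ref{shift}, almost every
$\omega$ has the following two properties.
\begin{itemize}
\item Outside an $\eta(\omega)$-null set, $F\mapsto W(\omega,U(F))$ takes only
countably many values.
\item For all $a\in\QQ^d$, the map $F\mapsto F+P_{W(\omega,U(F))}a$ preserves
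$\eta(\omega)$.
\end{itemize}
Fix such an $\omega$, and put $E_{V'}=\{F:W(\omega,U(F))=V'\}$. The restriction
of $\eta$ to $E_{V'}$ is invariant under the translations in $P_{V'}\QQ^d$, and
by continuity it is $V'$-invariant.

Let $V$ be essential. The set $D_V$ is defined in terms of directions only, so
the restriction of $\eta_V$ to $E_{V'}$ is also $V'$-invariant. All flats of
$E_{V'}$ have their direction in $V'$. By (\ref{span}), this restriction vanishes
unless $V\subseteq V'$. Thus $\eta_V$ is a countable sum of $V$-invariant
measures.
\end{proof}

\section{Proofs of Theorems \ref{indep} and \ref{structure}}\label{proof2}

Fix disjoint compact sets $I,J$ of $k$-dimensional subspaces. Let $\xi'$ be
obtained by keeping each flat of $\xi^J$ independently with probability $1/2$. We
realize the stationary pair $(\xi,\xi')$ on $\Omega=\MM\times\MM$, and $\T$ still
denotes the tail $\sigma$-algebra of $\xi$. Thinnings were already used by
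Kallenberg \cite{k2}, in connection with conditional intensities. Here the point
is that thinning loses no information about flats with direction in $I$.

\medskip

A \emph{test function} is a continuous function $h\ge0$ on $\A$ with compact
support, such that $|h(F-z)-h(F)|\le c|z|$ for some constant $c$. For a test
function $h\le1$ put
$$
G'=\prod_{F\in\xi'}(1-h(F)),\qquad
G=\EE(G'\,|\,\xi)=\prod_{F\in\xi^J}\big(1-\tfrac12h(F)\big).
$$
Below, $f\ge0$ is any bounded Borel function on $\A$ with compact support. In the
next lemma the measure $\nu$ may depend on the thinning.

\begin{lemma}\label{thin}
Let $\nu$ be a stationary random measure on $\Omega$, carried by the flats with
direction in $I$. Then for all bounded $\T$-measurable $Z$,
$$
\EE\big(ZG'\nu(f)\big)=\EE\big(ZG\,\nu(f)\big).
$$
\end{lemma}

\begin{proof}
By Section \ref{tail} we may assume that $Z$ is shift-Lipschitz and $|Z|\le1$.
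Let $h$ vanish outside $[B_r]$, and fix $M\in\NN$. Let $\rho$ be the $(M+1)$-st
smallest of the distances from the origin to the flats of $\xi^J$, with
$\rho=\infty$ if there are at most $M$ flats. Put
$$
\chi=\min\{1,(\rho-r-1)_+\},\qquad X=Z\chi\,(G'-G).
$$
The function $\chi$ is shift-Lipschitz. If $\chi>0$, then at most $M$ flats of
$\xi^J$ hit $B_{r+1}$, and so a shift by $|z|\le1$ changes $G'-G$ by at most
$2Mc|z|$. Hence $X$ is shift-Lipschitz. For $U\in I$ define
$$
X_N(U)=\int_{[0,1]^d}X\circ\theta_{NP_Ua}\,da .
$$
We claim that
\begin{equation}\label{uniform}
\sup_{U\in I}|X_N(U)|\to0\quad\hbox{in probability.}
\end{equation}

Condition on $\xi$. Then $X_N(U)$ is a centred function of finitely many
independent thinning decisions. Changing the decision for $F\in\xi^J$ changes it
by at most the volume $c_F$ of
$$
\{a\in[0,1]^d:\ \dist(NP_Ua,F)\le r,\ \ \chi\circ\theta_{NP_Ua}>0\}.
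$$
Each $a$ belongs to at most $M$ of these sets, so $\sum_Fc_F\le M$. By
compactness, $\|P_{U'^\perp}P_U\|\ge\gamma>0$ for all $U\in I$ and $U'\in J$.
Each of the sets therefore lies in a slab of width $2r/(\gamma N)$, and
$c_F\le c_1/N$ with $c_1=c_1(r,\gamma,d)$. The bounded differences inequality
\cite{mcd} gives
$$
\PP(|X_N(U)|>\varepsilon\,|\,\xi)
\le2\exp\Big(-\frac{2\varepsilon^2}{\sum_Fc_F^2}\Big)
\le2\exp\Big(-\frac{2\varepsilon^2N}{c_1M}\Big).
$$
The map $U\mapsto X_N(U)$ has a deterministic Lipschitz constant of order $N$,
and $I$ has an $N^{-2}$-net of size polynomial in $N$. A union bound over this
net proves (\ref{uniform}).

By (\ref{along}), applied to $\nu$,
$$
\EE\big(X\nu(f)\big)=\EE\int X_N(U(F))\,f(F)\,\nu(dF)
$$
for every $N$. Since $|X_N|\le1$ and $\nu(f)$ is integrable, (\ref{uniform})
shows that this is $0$. Finally let $M\to\infty$, so that $\chi\to1$.
\end{proof}

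\begin{proposition}\label{predict}
Let $\nu$ be as in Lemma \ref{thin}, and assume that it is a function of $\xi$.
Then
$$
\EE\big(\nu(f)\,|\,\sigma(\xi^J)\vee\T\big)=\EE\big(\nu(f)\,|\,\T\big)
\quad\hbox{a.s.}
$$
\end{proposition}

\begin{proof}
Put $\F=\sigma(\xi^J)\vee\T$ and $\F'=\sigma(\xi')\vee\T$, and let
$$
Y=\EE(\nu(f)\,|\,\F),\qquad Y'=\EE(\nu(f)\,|\,\F').
$$
Given $\F$, the thinning $\xi'$ is independent of $\xi$. So
$\EE(\nu(f)\,|\,\F\vee\F')=Y$, and hence $Y'=\EE(Y\,|\,\F')$.

Lemma \ref{thin} applies both to $\nu$ and to the stationary random measure
$\EE(\nu\,|\,\F')$. As $ZG'$ is $\F'$-measurable, we get
$$
\EE\big(ZG\,\nu(f)\big)=\EE\big(ZG'\nu(f)\big)=\EE(ZG'Y')=\EE(ZGY').
$$
For any test function $g$ and all small $t>0$ we can choose $h=2(1-e^{-tg})$,
which gives $G=e^{-t\xi^J(g)}$. The two outer terms are analytic in $t>0$, so
they also agree for $G=e^{-\xi^J(g)}$. These Laplace functionals determine finite
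measures on $\MM$. It follows that $Y=\EE(Y'\,|\,\F)$.

Thus each of the integrable variables $Y,Y'$ is a conditional expectation of the
other. Equality must then hold in Jensen's inequality for the strictly convex
function $\sqrt{1+x^2}$, and therefore $Y=Y'$ a.s.

Since $Y'$ is $\F'$-measurable, we have $Y'(\xi,\xi')=Y'(\pi_r\xi,\xi')$ for
every $r$. Given $\xi$, this variable is a.s.\ equal to the constant $Y$. This
remains true under the further condition that no flat hitting $B_r$ is kept,
because that event has positive probability given $\xi$. Under this condition
$\xi'$ is a thinning of $\pi_r\xi^J$. Taking the expectation over that thinning,
we see that $Y$ is a.s.\ equal to a function $Y_r$ of $\pi_r\xi$. So $Y$ is a.s.\
equal to the $\T$-measurable variable $\limsup_rY_r$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Fix $r\in\NN$, and group the flats of $\xi$ which hit $B_r$ into classes of
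parallel flats. The classes form a finite point process $\Xi$ on the standard
Borel space of finite nonempty sets of parallel flats. Its points have distinct
directions. Put $m=\EE(\Xi\,|\,\T)$, which is an a.s.\ finite measure.

Let $\Phi\ge0$ be a Borel function of a class, which vanishes unless the
direction is in $I$. Let $X\ge0$ be a function of $\xi^J$. We show that
\begin{equation}\label{factor}
\EE\big(\Xi(\Phi)X\,|\,\T\big)=m(\Phi)\,\EE(X\,|\,\T).
\end{equation}
For $F\in\xi$ put $\kappa(F)=\theta_z\xi^{\{U(F)\}}$, where $z\in F$. This is the
set of all flats parallel to $F$, seen from $F$. It does not depend on the choice
of $z$, and it is unchanged when $F$ and $\xi$ are translated together. So for
bounded Borel $g\ge0$, Proposition \ref{predict} applies to
$\nu=\sum_{F\in\xi^I}g(\kappa(F))\,\delta_F$. By a monotone class argument, every
sum
$$
\sum_{F\in\xi^I\cap[B_r]}\Psi(F,\kappa(F)),\qquad\Psi\ge0\hbox{ Borel},
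$$
has the same conditional expectation given $\sigma(\xi^J)\vee\T$ as given $\T$.
The variable $\Xi(\Phi)$ is such a sum: the class $K$ of $F$ is determined by
$(F,\kappa(F))$, and we take $\Psi=\Phi(K)/\#K$. This proves (\ref{factor}).

By induction,
$$
\EE\Big(\prod_{i=1}^n\Xi(\Phi_i)\,\Big|\,\T\Big)=\prod_{i=1}^nm(\Phi_i)
$$
if the $\Phi_i$ are supported on pairwise disjoint compact sets of directions.
Let $\Delta_n$ be the set of $n$-tuples of classes with distinct directions.
Countably many products of such supports cover $\Delta_n$, and on each of them
countably many choices of the $\Phi_i$ determine a finite measure. So a.s., for
all $n$, the $n$-th conditional factorial moment measure of $\Xi$ is the
restriction of $m^{\otimes n}$ to $\Delta_n$.

Write $m=m^0+\sum_Um^U$, where $m^U$ is the part of $m$ with direction $U$ and
$m^0$ charges no single direction. For Borel $h$ with values in $[0,1]$,
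expanding the product gives
\begin{align}
\EE\Big(\prod_{K\in\Xi}(1-h(K))\,\Big|\,\T\Big)
&=\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{\Delta_n}h^{\otimes n}\,dm^{\otimes n}
\nonumber\\
&=e^{-m^0(h)}\prod_U\big(1-m^U(h)\big). \label{gen}
\end{align}
The series converges absolutely because $m$ is finite. The generating functional
(\ref{gen}) factorizes over disjoint sets of directions. This gives the asserted
independence for the flats hitting $B_r$, and we let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Now each class is a single flat, and $m$ is the restriction of $\mu$ to $[B_r]$.
For $h$ with compact support, (\ref{gen}) becomes
$$
\EE\Big(\prod_{F\in\xi}(1-h(F))\,\Big|\,\T\Big)
=\prod_{\dim V=k}\big(1-\mu_V(h)\big)\prod_{\dim V>k}e^{-\mu_V(h)} .
$$
For $\dim V=k$ the total mass of $\mu_V$ is at most $1$, since the conditional
law is a.s.\ carried by configurations without parallel flats. The factors are
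thus the generating functionals of the processes in (i) and (ii). The
$V$-invariance of $\mu_V$ is Theorem \ref{main}, applied to $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poisson}]
We note first that a nonzero $V$-invariant measure on $\A$ with $\dim V>k$ has
infinite mass. Indeed, for each $F$ the set $\{z\in V:F+z\in[B_r]\}$ has density
zero in $V$. If the measure were finite, averaging over $z$ would show that it
vanishes on every $[B_r]$.

(a) If $\T$ is trivial, then $\mu=\EE\xi$ is invariant. The components in (i) are
then invariant and finite, so they vanish, and $\xi$ is Poisson. The converse is
Kolmogorov's zero-one law.

(b) An essential subspace with $k<\dim V<d$ would give infinitely many flats with
direction in $V$, which is excluded. The case $\dim V=k$ is excluded by the
assumption on $\mu$. Only $V=\RR^d$ remains.
\end{proof}

\section{Comparison with known examples, and two applications}\label{comp}

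The classical examples show that none of the components in Theorems \ref{main}
and \ref{structure} can be omitted. For $k\le j<d$, take an isotropic stationary
Poisson process of $j$-flats, and put on each of them the motion invariant
measure of the $k$-flats it contains (cf.\ \cite{p76,kbook}). The essential
subspaces $V$ of the resulting measure $\eta$ are the directions of the
$j$-flats, and $\eta_V$ is invariant under no translation outside $V$. The
intensity $\EE\eta$ is isotropic, so the hypothesis of Corollary \ref{invariance}
cannot be imposed on $\EE\eta$ instead of $\eta$. For $j>k$, the Cox process
directed by $\eta$ has no parallel flats and is not mixed Poisson.

\medskip

Part (i) of Theorem \ref{structure} is illustrated by Kallenberg's construction
\cite{k77}. Write flats as $\{(x+vb,b):b\in\RR^k\}$, with $x\in\RR^{d-k}$ and a
matrix $v$. Translations act on the pairs $(x,v)$ by volume preserving affine
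maps which fix $v$. Hence the points with $\|v\|\le1$ of a Haar-random affine
unimodular lattice form a stationary flat process $\xi$. Almost surely, the
projection of the lattice to the $v$-coordinates is injective and has dense
image. So there are no parallel flats, and the points of $\pi_r\xi$ generate the
whole affine lattice for every $r$. Thus $\mu=\xi$, and all essential subspaces
have dimension $k$.

\medskip

For $k=1$ the pair $(x,v)$ is a free particle in $\RR^{d-1}$ with position $x$
and velocity $v$, and the flat is its world line. Stationarity means invariance
in law under space translations and time evolution. By restricting to bounded
velocities, we obtain the following from Corollaries \ref{invariance} and
\ref{poisson}, in every space dimension.
\begin{itemize}
\item A stationary measure-valued solution of $\partial_tu+v\cdot\nabla_xu=0$
with finite mean density is a.s.\ constant in space and time, provided that its
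velocities a.s.\ charge no affine hyperplane.
\item A stationary state of the ideal gas with finite density, distinct
velocities and trivial spatial tail $\sigma$-algebra is a Poisson process.
\end{itemize}
Eyink and Spohn \cite{es} obtained mixtures of Poisson states under the
assumption of finite entropy density. No such regularity is needed here.

\medskip

Corollary \ref{invariance} also has a consequence for arbitrary deterministic
systems of flats. In a very large window, the local density of flats is almost
constant near most points, unless the flats through a point tend to be nearly
parallel to a hyperplane. The latter property resembles the planiness of
Besicovitch sets \cite{klt}. To measure it, put
$$
\Gamma_{r,\delta}(m)=\sup_{|e|=1}
m\{F:\ \dist(0,F)<r,\ |P_{U(F)}e|<\delta\}.
$$

\begin{corollary}
Let $R_n\to\infty$ and $m_n\in\MM$, with $m_n([B_{2R_n}])=O(R_n^{d-k})$. Put
$\eta_n=\theta_{z_n}m_n$, where $z_n$ is uniformly distributed in $B_{R_n}$.
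Assume that for all $r,\varepsilon>0$,
$$
\lim_{\delta\to0}\limsup_{n\to\infty}
\PP\big(\Gamma_{r,\delta}(\eta_n)>\varepsilon\big)=0 .
$$
Then $(\theta_a\eta_n)(f)-\eta_n(f)\to0$ in probability, for all $a\in\RR^d$ and
all continuous $f$ with compact support.
\end{corollary}

\begin{proof}
The $r$-neighbourhood of a flat occupies a fraction $O((r/R_n)^{d-k})$ of
$B_{R_n}$. So $\EE\eta_n([B_r])$ is bounded in $n$, and $(\eta_n)$ is tight. Any
limit $\eta$ in distribution along a subsequence is stationary, because
$R_n\to\infty$, and it satisfies (\ref{intensity}) by Fatou's lemma. The function
$\Gamma_{r,\delta}$ is lower semicontinuous, so the hypothesis implies that
$\eta$ has a.s.\ no outer degeneracy. By Corollary \ref{invariance}, $\eta$ is
a.s.\ invariant. Hence $0$ is the only possible limit in distribution of
$(\theta_a\eta_n)(f)-\eta_n(f)$.
\end{proof}

\end{document}
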